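\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ESF}{\op{ESF}}
\newcommand{\tr}{\op{tr}}
\newcommand{\fix}{\op{fix}}
\newcommand{\cost}{\op{cost}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The spectral gap of two random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cayley graph generated by two random elements of $S_n$ has spectral gap at least $(\log n)^{-O(1)}$ with high probability. The gap is conjectured to be bounded away from zero, and the bound of Helfgott, Seress, and Zuk is $n^{-3-o(1)}$. More generally, our bound holds for any fixed number $t\geq2$ of Ewens-random permutations, with any parameter, unless they generate an intransitive group.
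\end{abstract}

\maketitle

\section{Introduction}

The Laplacian of a tuple $X=(x_1,\dots,x_t)$ of elements of $S_n$ is
\[
  \Lap=\Lap_X=\frac1{2t}\sum_{i=1}^t (2-x_i-x_i^{-1}).
\]
Let $\gamma(X)$ be its smallest eigenvalue in any irreducible representation of $S_n$ other than the trivial and sign representations. Thus $\gamma(X)>0$ if and only if $\langle X\rangle\geq A_n$, and in that case the Cayley graph of $\langle X\rangle$ has spectral gap at least $\min(\gamma(X),2/t)$.

In this language, Dixon's theorem~\cite{dixon} says that $\gamma(\pi_1,\pi_2)>0$ for almost all pairs $\pi_1,\pi_2$. Eberhard~\cite{eberhard} extended it to the Ewens distribution $\ESF(\alpha,n)$, under which the probability of $\pi$ is proportional to $\alpha^{C(\pi)}$, with $C(\pi)$ the number of cycles. (The case $\alpha=1$ is the uniform distribution, and $\alpha=0$ means a uniform $n$-cycle.) He showed that $t$ such permutations generate at least $A_n$ with probability $e^{-n(\alpha/n)^t}+o(1)$.

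One would like to know not just whether random permutations generate, but how well. A long-standing conjecture predicts that they generate an expander, that is, that $\gamma(\pi_1,\pi_2)\gg1$ with high probability (see for example \cite[Section~6.2]{vanhandel}). We prove this up to a power of $\log n$, for every $t\geq 2$ and throughout the Ewens family.

\begin{theorem}\label{main}
There is an absolute constant $B$ with the following property. Let $t\geq2$ be fixed, let $\alpha=\alpha(n)\geq0$ be arbitrary, and let $\pi_1,\dots,\pi_t$ be independent with distribution $\ESF(\alpha,n)$. Then
\[
  P\bigl(\gamma(\pi_1,\dots,\pi_t)\geq(\log n)^{-B}\bigr)=e^{-n(\alpha/n)^t}+o(1).
\]
\end{theorem}

\begin{corollary}\label{cor}
With probability $1-o(1)$, the Cayley graph generated by two uniformly random elements of $S_n$ has spectral gap at least $(\log n)^{-B}$.
\end{corollary}

The graph in the corollary has degree $4$ and $N\geq n!/2$ vertices. The assertion is that every set of at most $N/2$ vertices has a boundary of at least $(\log\log N)^{-O(1)}$ times its size. In particular the graphs in Theorem~\ref{main} have diameter and mixing time $n(\log n)^{O(1)}$.

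The best earlier bound that we know of is due to Helfgott, Seress, and Zuk~\cite{hsz}, who built on work of Babai and Hayes~\cite{babai-hayes}.

\begin{theorem}[Helfgott--Seress--Zuk, 2015]
With probability $1-o(1)$, the graph in Corollary~\ref{cor} has spectral gap at least $n^{-3}(\log n)^{-O(1)}$.
\end{theorem}

Their proof writes $3$-cycles as words of length about $n$, which inevitably costs a power of $n$. Kassabov~\cite{kassabov} constructed bounded expanding generating sets of $S_n$, but these are far from random. Random pairs do expand in simple groups of Lie type of bounded rank~\cite{bg,bggt}. The proof of this relies on all nontrivial representations having dimension at least $|G|^c$, which fails badly for $A_n$.

More is known about small representations. Let $\Omega_k$ be the set of $k$-tuples of distinct points, and let $\gamma_k=\gamma_k(X)$ be the smallest eigenvalue of $\Lap$ on functions on $\Omega_k$ of mean zero, so that $\gamma_1\geq\gamma_2\geq\cdots$. For uniformly random $X$, Friedman, Joux, Roichman, Stern, and Tillich~\cite{fjrst} proved that $\gamma_k\gg_k1$ for fixed $k$, and Cassidy~\cite{cassidy} found the asymptotic value of $\gamma_k$ for $k\leq n^{1/20-\epsilon}$. Our work is to get from short tuples to the whole group. For this only one generator needs to be random.

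\begin{theorem}\label{reduction}
For every $A>0$ there is a $B$ such that the following holds for each fixed $t\geq2$. Let $x_2,\dots,x_t\in S_n$ be arbitrary, let $x_1\sim\ESF(\alpha,n)$ with $\alpha\leq n(\log n)^{-B}$, and let $r=\lceil\log^2n\rceil$. Then with probability $1-o(1)$, uniformly in $\alpha,x_2,\dots,x_t$,
\[
  \gamma_r(X)\geq(\log n)^{-A}\quad\Longrightarrow\quad\gamma(X)\geq(\log n)^{-B}.
\]
\end{theorem}

The last stage of the proof needs no randomness at all.

\begin{theorem}\label{long}
For every $A>0$ there is a $B$ such that, if $n$ is large and $n(\log n)^{-A}\leq k\leq n$, then $\gamma(X)\geq(\log n)^{-B}\gamma_k(X)$ for every tuple $X$.
\end{theorem}

These statements may be compared with Aldous' conjecture, proved in \cite{clr}, according to which $\gamma=\gamma_1$ for generating sets of transpositions. See \cite{pp} for related questions about other generating sets.

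Here is the idea behind Theorem~\ref{reduction}. A small eigenvalue on $k$-tuples leads to a nearly invariant way of labelling tuples that carries a lot of information. Repeating the labelling on many subtuples almost determines the tuple, and this forces a random word to be close to the identity unreasonably often. That cannot happen both for $X$ and for a typical small perturbation $X'$, because the values of a random word at $X$ and at $X'$ drift apart at a steady rate. So it is unlikely to happen for $X$. We never compute the distribution of a word, and we do not use the classification of finite simple groups.

Several ingredients have antecedents. The use of eigenvalue multiplicities goes back to Sarnak and Xue~\cite{sx}. Lemma~\ref{eigen} is modelled on the theorem of Arora, Barak, and Steurer~\cite{abs} that many small eigenvalues force a small nonexpanding set. Lemma~\ref{boost} is an entropic version of the splitting argument of Babai~\cite{babai} and Pyber~\cite{pyber} for doubly transitive groups. Lemma~\ref{drift} is suggested by random walks on lamplighter groups and the principle that positive speed implies positive entropy~\cite{kv,varopoulos}.

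We do not prove the expander conjecture itself. The exponent $B$ that we obtain is large, and we have not tried to optimize it. Removing the last factor of $\log n$ appears to need another idea, since we exploit a multiplicity of only $e^{O(k)}$ in a space of dimension $n^{O(k)}$. It would also be interesting to know whether the implication in Theorem~\ref{reduction} holds for every $X$.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and $r=\lceil\log^2n\rceil$. The number of fixed points of $x$ is $\fix(x)$, and $d(x,y)$ is the number of points at which $x$ and $y$ differ. The integer $t\geq2$ is fixed and $n$ is large. Constants implied by $O$ and $\ll$ may depend on $t$, and all estimates are uniform in $\alpha$.

Representations are real and orthogonal. The \emph{energy} of a vector $v$ is
\[
  \En(v)=\langle\Lap v,v\rangle=\frac1{2t}\sum_{i=1}^t\|x_iv-v\|^2.
\]
By the triangle inequality, replacing a function of several variables by its $\ell^2$ norm in some of them does not increase its energy.

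The random word $W_\ell$ is built during the time interval $[0,\ell]$ by adding letters on the left at rate $1$, each chosen uniformly from the $t$ generators and their inverses. Thus $e^{-\ell\Lap}=E\,W_\ell(X)$.

\section{Short tuples}

We deal with tuples in order of increasing length, starting with length $r$. In the uniform case we quote the following result of \cite{cassidy}.

\begin{theorem}[Cassidy]\label{cassidy}
Fix $t\geq2$ and $\epsilon>0$, and let $k\leq n^{1/20-\epsilon}$. If $Y\in S_n^t$ is uniformly random then $\gamma_k(Y)\geq1-\sqrt{2t-1}/t-\epsilon$ with probability $1-o(1)$.
\end{theorem}

To transfer this to the Ewens distribution we first consider the action on points.

\begin{lemma}\label{points}
Assume $n(\alpha/n)^t\leq\log n$, and let $X=(\pi_1,\dots,\pi_t)$ be as in Theorem~\ref{main}. With probability $1-o(1)$, if $\langle X\rangle$ is transitive then $\gamma_1(X)\gg\log^{-4}n$.
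\end{lemma}
\begin{proof}
Call a $k$-set $S$ \emph{nearly invariant} if $|\pi_iS\setminus S|\leq k/\log^2n$ for all $i$. By Cheeger's inequality it suffices to exclude such sets for $1\leq k\leq n/2$. Transitivity does this for $k<\log^2n$. For larger $k$ we show that their expected number is at most $n^te^{-k/2}$. If $\alpha<1$ then $\ESF(\alpha,n)$ has density at most $n$ with respect to the uniform distribution, so it is enough to prove the bound $e^{-k/2}$ for $\alpha\geq1$.

The probability that $\pi_1S=S$ is (see \cite[Section~3]{eberhard})
\[
  p_k=\prod_{i=1}^k\frac{\alpha+i-1}{\alpha+n-k+i-1}
  \leq\min\left\{\binom nk^{-1}e^{\alpha(1+\log n)},\ \Bigl(\frac{2(\alpha+k)}n\Bigr)^k\right\}.
\]
A permutation $\pi$ with $|\pi S\setminus S|=j$ is the product of one preserving $S$ and $j$ transpositions, and each transposition changes the weight by a factor of at most $\alpha\leq n$. Since $\sum_{j\leq k/\log^2n}n^{3j}=e^{o(k)}$, the expected number of nearly invariant $k$-sets is at most $\binom nkp_k^te^{o(k)}$.

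If $k\geq\alpha\log^2n$, the first bound for $p_k$ shows that this is at most $2^{-k+o(k)}$. Otherwise $\log^2n\leq k=o(n)$, and the second bound shows that its $k$th root is
\[
  O\bigl(n(\alpha/n)^t/k+(k/n)^{t-1}\bigr)=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{transfer}
If $X,Y\in S_n^t$ satisfy $\sum_id(x_i,y_i)\leq m$ and $\gamma_1(X)>0$, then
\[
  \gamma_k(Y)\ll k\,\gamma_k(X)/\gamma_1(X)+km/n.
\]
\end{lemma}
\begin{proof}
Let $v$ be a unit vector on $\Omega_k$ of mean zero with $\En_X(v)=\gamma_k(X)$. Let $Z$ consist of the points $a$ and $y_ia$ for which $x_ia\neq y_ia$, so $|Z|\leq2m$. If $\phi$ is the square root of the marginal of $v^2$ on one coordinate, then $\En_X(\phi)\leq\gamma_k(X)$. So the squared distance from $\phi$ to its mean is at most $\gamma_k(X)/\gamma_1(X)$, and
\[
  \sum_{a\in Z}\phi(a)^2\leq2\gamma_k(X)/\gamma_1(X)+4m/n.
\]
The mass of $v^2$ on tuples meeting $Z$ is at most $k$ times this. Finally, $\En_Y(v)$ exceeds $\En_X(v)$ by at most a constant times that mass.
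\end{proof}

\begin{theorem}\label{short}
In the situation of Lemma~\ref{points}, with probability $1-o(1)$, if $\langle X\rangle$ is transitive then $\gamma_r(X)\gg\log^{-6}n$.
\end{theorem}
\begin{proof}
Cutting each cycle of $\pi$ at a random place and joining the pieces in random order gives an $n$-cycle within distance $C(\pi)$ of $\pi$. If the law of $\pi$ is conjugation-invariant then this $n$-cycle is uniform. We have
\begin{equation}\label{cycles}
  E\,C(\pi_i)=1+\sum_{j=1}^{n-1}\frac{\alpha}{\alpha+j}\ll1+\alpha\log n.
\end{equation}
Passing through $n$-cycles, we can therefore couple $X$ with a uniform $Y\in S_n^t$ so that $\sum_id(\pi_i,y_i)\leq n^{1-1/(2t)}$ with probability $1-o(1)$. Now apply Theorem~\ref{cassidy} and the two lemmas.
\end{proof}

\section{Tuples of intermediate length}

Throughout this section $T$ is an integer with $\log^4n\leq T\leq(\log n)^{O(1)}$, and $k_0=\lfloor n/T^{50}\rfloor$. Call $X$ \emph{good} if $\gamma_r(X)\geq10(\log n)/T$. We will show that a good $X$ almost always has $\gamma_{k_0}(X)>T^{-200}$.

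For a probability measure $p$ on $[n]^2$, let $\bar p$ be obtained by averaging $p$ separately over the diagonal and over its complement. If $X$ is good then, since $\gamma_1\geq\gamma_2\geq\gamma_r$,
\begin{equation}\label{mix}
  \|e^{-T\Lap}p-\bar p\|_1\leq n^{-9}.
\end{equation}

We write $H$ and $I$ for Shannon entropy and mutual information, and use the inequalities of Pinsker and Fano freely. A \emph{density matrix} is a positive semidefinite matrix $\varrho$ of trace $1$. Its entropy $S(\varrho)=-\tr(\varrho\log\varrho)$ lies between $-\log\|\varrho\|$ and the logarithm of the dimension. The Gibbs variational principle states that, for symmetric $G$,
\begin{equation}\label{gibbs}
  \log\tr e^{-G}\geq S(\varrho)-\tr(\varrho G),
\end{equation}
with equality when $\varrho$ is proportional to $e^{-G}$.

Suppose $x_1,\dots,x_t$ act on a finite set $\Omega$. An \emph{observation} on $\Omega$ assigns to each $\omega\in\Omega$ a probability distribution $q_\omega$ on a finite set of labels. We always draw $\omega$ uniformly and then draw the label $L$ from $q_\omega$. Define
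\[
  \cost(L)=\max_iE\|q_{x_i\omega}-q_\omega\|_1.
\]
This is the largest $\ell^1$ distance between the laws of $(x_i\omega,L)$ and $(\omega,L)$. If several observations are made independently given $\omega$, the cost of the combined observation is at most the sum of the costs.

For any observation, the Laplacian on $\R^\Omega$ satisfies
\begin{equation}\label{holevo}
  \log\tr e^{-\ell\Lap}\geq I(\omega;L)-\ell\cost(L).
\end{equation}
To see this, let $f_y(\omega)=P(\omega\mid L=y)^{1/2}$ and $\varrho=\sum_yP(L=y)f_yf_y^{\top}$. Holevo's bound \cite[Theorem~12.1]{nc} states that $I(\omega;L)\leq S(\varrho)$. The inequality $(\sqrt a-\sqrt b)^2\leq|a-b|$ gives $\tr(\varrho\Lap)\leq\cost(L)$. Now use \eqref{gibbs}.

Our first lemma goes in the opposite direction, from a small eigenvalue to a cheap and informative observation.

\begin{lemma}\label{eigen}
Suppose $X$ is good and $\gamma_{k_0}\leq T^{-200}$. Then for some $1\leq K\leq4k_0$ there is an observation on $[n]^K$ with
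\[
  \cost(L)\leq T^{-90},\qquad I(\omega;L)\geq K/T.
\]
\end{lemma}
\begin{proof}
Put $\epsilon=T^{-200}$ and $\delta=1/\log n$.

\emph{Step 1: an eigenvector that is spread out.} Choose $1\leq k\leq k_0$ to minimize $(\gamma_k+\epsilon)k^\delta$. Then $\gamma_k\leq6\epsilon$, so $k>r$ because $X$ is good. Moreover
\begin{equation}\label{minimal}
  \gamma_i>(k/i)^\delta\gamma_k\qquad(1\leq i<k).
\end{equation}
Let $v$ be an eigenvector on $\Omega_k$ of mean zero with eigenvalue $\gamma_k$, extended by zero to $[n]^k$. Since $\gamma_{k-1}>\gamma_k$, the sum of $v$ over any one coordinate vanishes identically.

Let $j=\lfloor k/(100\log n)\rfloor$ and $h=k-j$. Regard $v$ as a function $\xi\colon\Omega_h\to\R^{[n]^j}$. Until Step~4, inner products and energies of functions on $\Omega_h$ and $\Omega_{2h}$ refer to the uniform probability measure. Scale $\xi$ so that $\phi(\omega)=\|\xi(\omega)\|$ satisfies $E\phi^2=1$. Then
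\[
  \gamma_h\bigl(1-(E\phi)^2\bigr)\leq\En(\phi)\leq\gamma_k,
\]
so \eqref{minimal} gives $(E\phi)^2\geq1-(h/k)^\delta\gg\log^{-2}n$. Applying Cauchy--Schwarz separately on $\{\phi\leq1\}$ and $\{\phi>1\}$ gives $E\phi\leq2(E\min(1,\phi^2))^{1/2}$. Therefore
\begin{equation}\label{spread}
  E\min(1,\phi^2)\gg\log^{-2}n.
\end{equation}

\emph{Step 2: many eigenvectors.} Let $\Omega=\Omega_{2h}$, and group its coordinates into $h$ pairs. Each $s\in\{0,1\}^h$ selects a subtuple $\omega_s\in\Omega_h$ with one entry from each pair. Let $\xi_s(\omega)=\xi(\omega_s)$.

These functions are nearly orthogonal. Suppose $s$ and $s'$ differ in $q$ places, and after reordering write $\omega_s=(a,b)$ and $\omega_{s'}=(a,c)$, with $b,c$ of length $q$. Given $a$ and $b$, the tuple $c$ is uniform among the $q!\binom{n-h}q$ injective tuples disjoint from both. By the vanishing of coordinate sums, summing an entry of $c$ over the points outside $b$ gives minus the sum over the points in $b$. Doing this for each entry in turn, we get
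\[
  \sum_c\xi(a,c)=(-1)^q\sum_{b'}\xi(a,b'),
\]
where $b'$ runs over the $q!$ reorderings of $b$. Hence
\[
  |\langle\xi_s,\xi_{s'}\rangle|\leq\binom{n-h}q^{-1}\leq\Bigl(\frac h{n-h}\Bigr)^q,
\]
and the Gram matrix of the $\xi_s$ has norm at most $(1+h/(n-h))^h=e^{o(h)}$.

For each $\omega$, let $(\eta_s(\omega))_s$ be the nearest point of the unit ball to the vector $(2^{-h/2}\xi_s(\omega))_s$. Projection to the unit ball is $1$-Lipschitz and commutes with orthogonal maps, so $\sum_s\En(\eta_s)\leq\gamma_k$. By concavity and \eqref{spread},
\[
  w:=\sum_s\|\eta_s\|^2=E\min\Bigl(1,2^{-h}\sum_s\phi(\omega_s)^2\Bigr)\gg\log^{-2}n.
\]
Let $\varrho=w^{-1}\sum_s\eta_s\eta_s^{\top}$, a density matrix on the space of functions on $\Omega\times[n]^j$. We have $\eta_s=2^{-h/2}\chi\xi_s$ for a single function $\chi\colon\Omega\to[0,1]$, so $\|\varrho\|\leq2^{-h+o(h)}$. Also $\tr(\varrho\Lap)\leq6\epsilon/w$, and $\tr(\varrho V)\leq EV/w$ for every function $V\geq0$ on $\Omega$, acting by multiplication.

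\emph{Step 3: a potential.} Let $\ell=wh/(100\epsilon)$. For $V\geq0$ consider the matrix $G=\ell\Lap+V$ on $\R^\Omega$, and let $Z=\tr e^{-G}$. Up to a scalar matrix, $-G$ has nonnegative entries. So $e^{-G/2}$ has nonnegative entries, and $Z$ is a sum of nonnegative weights of closed walks. Each closed walk has at most $n^j$ closed lifts to $\Omega\times[n]^j$, so the corresponding trace there is at most $n^jZ\leq e^{h/50}Z$. Applying \eqref{gibbs} to $\varrho$ now gives
\begin{equation}\label{Zlower}
  \log Z\geq(\log2-0.08-o(1))h-EV/w\geq0.6h-EV/w.
\end{equation}

Let $\Theta=e^{h/2}$, and choose $V\geq0$ to minimize $Z+\Theta\,EV$. Since $\partial Z/\partial V(\omega)=-e^{-G}(\omega,\omega)$, we have
\begin{equation}\label{diagonal}
  e^{-G}(\omega,\omega)\leq\Theta/|\Omega|,\quad\text{with equality if }V(\omega)>0.
\end{equation}
In particular $Z\leq\Theta$, so $EV\geq wh/10$ by \eqref{Zlower}. By \eqref{diagonal} and the case of equality in \eqref{gibbs},
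\[
  \ell\tr(\Lap e^{-G})+\Theta\,EV=\tr(Ge^{-G})\leq Z\log(|\Omega|/Z)\leq2hZ\log n+1.
\]
Both terms on the left are nonnegative. Writing $\theta=Z/\Theta$, we conclude that
\begin{equation}\label{two-bounds}
  \theta\gg\log^{-3}n,\qquad\tr(\Lap e^{-G})/\Theta\ll\epsilon\log^3n.
\end{equation}

\emph{Step 4: the observation.} Let $U=e^{-G/2}$ and $p(\omega,y)=U(\omega,y)^2/\Theta$ for $\omega,y\in\Omega$. The total mass of $p$ is $\theta$, and by \eqref{diagonal} its row and column sums are at most $1/|\Omega|$. Define an observation by giving $(\omega,L)=(\omega,y)$ probability $p(\omega,y)$, with one extra label to absorb the remaining mass in each row. The extra label at most doubles the cost. So by Cauchy--Schwarz and \eqref{two-bounds},
\[
  \cost(L)\leq4\Theta^{-1}\|U\|_{\mathrm{HS}}\max_i\|x_iU-U\|_{\mathrm{HS}}\ll(\epsilon\log^3n)^{1/2}.
\]
The contribution of the extra label to $I(\omega;L)$ is nonnegative. The entries of $U$ are nonnegative and sum to at most $|\Omega|$, because $\|U\|\leq1$. Thus by Jensen's inequality
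\[
  I(\omega;L)\geq\sum p\log(p|\Omega|^2)\geq-2\theta\log\frac{\sum\sqrt p}{\theta|\Omega|}\geq2\theta\log(\theta\sqrt\Theta)\gg\frac h{\log^3n}.
\]

Finally let $K=4h$. A uniform element of $[n]^K$ has at least $2h$ distinct entries with probability at least $1/2$. When it does, apply our observation to the first $2h$ of them, and otherwise report failure. This does not increase the cost and at worst halves the information.
\end{proof}

Next we improve the observation until it almost determines the tuple.

\begin{lemma}\label{boost}
Suppose $X$ is good and there is an observation on $[n]^K$ with $\cost(L)\leq T^{-90}$ and $I(\omega;L)\geq K/T$. If $T^{40}K\leq K'\leq2T^{40}K$, then there is an observation on $[n]^{K'}$ with
\[
  \cost(L')\leq T^{-19},\qquad H(\omega\mid L')\leq K'/T^9.
\]
\end{lemma}
\begin{proof}
Denote the input of the given observation by $z\in[n]^K$. By first reordering the coordinates at random, and including the ordering in the label, we may assume that all information quantities are symmetric in the coordinates. We have
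\[
  K/T\leq I(z;L)=\sum_{i=0}^{K-1}I(z_{i+1};z_{\leq i},L),
\]
and each term is at most $\log n\leq T$. So there is some $i\leq K-K/(2T^2)$ such that $I(z_c;z_{\leq i},L)\geq1/(2T)$ for every $c>i$.

Let $u\in[n]$ be uniform and independent. The law of $(z_c,z_{\leq i},L)$ has density at most $n$ with respect to that of $(u,z_{\leq i},L)$. Since $x\log x\leq(x-1)(1+\log n)$ for $1\leq x\leq n$, their total variation distance is at least $T^{-2}$. Hence there is a $\{0,1\}$-valued function $\psi_c$ with
\begin{equation}\label{test}
  \kappa_c:=E\psi_c(z_c,z_{\leq i},L)-E\psi_c(u,z_{\leq i},L)\geq T^{-2}.
\end{equation}

Let $M=T^{28}$. Divide the coordinates of $\omega\in[n]^{K'}$ into $M$ \emph{blocks} of size $i$, then $K-i$ \emph{columns} of a common size $M'$, indexed by $c=i+1,\dots,K$, and fewer than $K$ leftovers. Here $M\leq M'\leq4T^{42}$. Let $J$ be the set of coordinates outside the columns, so $|J|\leq2K'/T^{12}$.

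In a \emph{trial} we choose one block and one coordinate from each column, uniformly and independently. We apply the given observation to the resulting $K$-tuple $z$, and record the choices and the label. Let $L'=(\Lambda_1,\dots,\Lambda_R)$ be the record of $R=T^{71}$ independent trials on $\omega$. Its cost is at most $T^{-19}$. It suffices to prove that
\begin{equation}\label{goal}
  H(\omega_a\mid\omega_J,L')\leq T^{-10}\qquad(a\notin J),
\end{equation}
for then $H(\omega\mid L')\leq|J|\log n+K'/T^{10}\leq K'/T^9$.

Fix $a$, in column $c$ say. Since $H(\omega_a)=\log n$, there is some $s<R$ for which $F=(\omega_J,\Lambda_1,\dots,\Lambda_s)$ satisfies
\begin{equation}\label{plateau}
  I(\omega_a;\Lambda_{s+1}\mid F)\leq(\log n)/R.
\end{equation}
Draw $b$ from the conditional law of $\omega_a$ given $F$, independently of everything else given $F$, and let $\theta=P(b\neq\omega_a)$. Let $\mathcal A$ be the event that trial $s+1$ chooses the coordinate $a$. It has probability $1/M'$ and is independent of $(\omega,F,b)$. From now on $z$ and $L$ refer to that trial, and we condition on $\mathcal A$, so that $z_c=\omega_a$. We estimate
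\[
  \Delta=E\psi_c(\omega_a,z_{\leq i},L)-E\psi_c(b,z_{\leq i},L)
\]
in two ways.

First, $(z_{\leq i},L)$ is a function of $(F,\Lambda_{s+1})$. Conditioning on $\mathcal A$ multiplies the bound \eqref{plateau} by at most $M'$. So Pinsker's inequality gives
\begin{equation}\label{Delta-small}
  |\Delta|\ll(M'(\log n)/R)^{1/2}\ll T^{-14}.
\end{equation}

Second, we determine the approximate joint law of $z$ and $b$. Applying a generator to $\omega_a$ and $\omega_J$ changes the law of $(\omega_a,F)$ by at most $T^{-19}$ in $\ell^1$. The passage from this law to the law of $(\omega_a,b)$ is equivariant and $3$-Lipschitz in $\ell^1$. So each generator moves the law of $(\omega_a,b)$ by at most $3T^{-19}$, and $e^{-T\Lap}$ moves it by at most $3T^{-18}$. By \eqref{mix} it is within $O(T^{-18})$ of the law under which $b=\omega_a$ with probability $1-\theta$ and $b$ is uniform and independent otherwise.

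Let $Q$ be the set of coordinates other than $a$ chosen in the trial. It contains any given coordinate with probability at most $1/M$. As the coordinates of $\omega$ are independent, the chain rule gives
\[
  I(\omega_Q;b\mid\omega_a,Q)\leq\sum_{q\neq a}P(q\in Q)\,I(\omega_q;b\mid\omega_a,\omega_{<q})\leq\frac{\log n}M.
\]
So up to an error $O(T^{-14}\sqrt{\log n})$ in $\ell^1$, the entries of $z$ other than $z_c$ are independent of $(\omega_a,b)$. The label $L$ is produced from $z$ using fresh randomness. Altogether,
\[
  \Delta=\theta\kappa_c+O\bigl(T^{-14}\sqrt{\log n}\bigr).
\]
Comparing this with \eqref{test} and \eqref{Delta-small} gives $\theta\leq T^{-11}$. By Fano's inequality $H(\omega_a\mid F)\leq\theta\log(en/\theta)\leq T^{-10}$, which proves \eqref{goal}.
\end{proof}

Say that $X$ is \emph{$K$-exceptional} if it is good and there is an observation on $[n]^K$ with $\cost(L)\leq T^{-19}$ and $H(\omega\mid L)\leq K/T^9$. The key point is that exceptional tuples repel one another.

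\begin{lemma}\label{drift}
Let $T^{10}\leq K\leq n/T^9$ and $m=\lceil n/K\rceil$. Suppose $X$ and $X'$ agree except for their first entries $x$ and $x'$, and that
\begin{equation}\label{separated}
  d(x,x')\leq3m,\qquad d\bigl(x^{T^2},(x')^{T^2}\bigr)\geq mT^2/10.
\end{equation}
Then $X$ and $X'$ are not both $K$-exceptional.
\end{lemma}
\begin{proof}
Suppose they are. Let the $i$th generator act on $[n]^2$ as $(x_i,x_i')$, and let $\Lap'$ be the Laplacian of this action. We keep $\Lap$ for the action by $(x_i,x_i)$, and use counting measure on $[n]^2$. Let $D$ be the diagonal. The set $\Gamma_\ell=W_\ell D$ is the graph of a permutation, and
\[
  N_\ell:=|\Gamma_\ell\cap D|=n-d(W_\ell(X),W_\ell(X')).
\]
Each new letter changes $N_\ell$ by at most $3m$.

We first claim that
\[
  a:=n-EN_{T^4}=\langle(1-e^{-T^4\Lap'})1_D,1_D\rangle\gg mT^2.
\]
Let $f$ be the projection of $1_D$ to the eigenspaces of $\Lap'$ with eigenvalue at most $T^{-4}$. Then $\|1_D-f\|^2\leq2a$ and $\langle\Lap'f,f\rangle\leq2a/T^4$. Hence the $T^2$th power of the first generator moves $f$, and so also $1_D$, a distance $O(\sqrt a)$. But the square of the distance that it moves $1_D$ is $2d(x^{T^2},(x')^{T^2})$. The claim follows from \eqref{separated}.

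Next we show that $N_\ell$ drifts downwards. Divide time into \emph{rounds} of length $T+T^4$, and suppose a round starts at $\Gamma$, with $|\Gamma\cap D|=N$. Running the two actions with the same word shows that
\[
  \|e^{-T\Lap'}1_\Gamma-e^{-T\Lap}1_\Gamma\|_1\leq2E\,d(W_T(X),W_T(X'))\leq6mT.
\]
So by \eqref{mix}, $e^{-T\Lap'}1_\Gamma$ is within $7mT$ in $\ell^1$ of
\[
  \frac Nn1_D+\frac{n-N}{n(n-1)}1_{D^c}.
\]
Take the inner product with $e^{-T^4\Lap'}1_D$. This function has values in $[0,1]$, mass $n-a$ on $D$, and mass $a\leq n$ on $D^c$. We find that the change $Y$ in $N$ during the round satisfies
\[
  EY\leq-aN/n+2+7mT.
\]
In particular $EY\leq-mT$ if $N\geq n/2$.

Now $|Y|$ is at most $3m$ times a Poisson variable of mean at most $2T^4$. Put $\lambda=1/(mT^8)$. From $e^y\leq1+y+y^2e^{|y|}$ we get $Ee^{\lambda Y}\leq1+\lambda EY+O(T^{-8})$. This is at most $1-T^{-7}/2$ if $N\geq n/2$, and at most $2$ in any case. So if $F_j$ is the expectation of $e^{\lambda N}$ after $j$ rounds, then
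\[
  F_{j+1}\leq(1-T^{-7}/2)F_j+2e^{\lambda n/2}.
\]
Since $F_0=e^{\lambda n}$ and $K/(2T^8)\leq\lambda n\leq K/T^8$, we get $F_K\leq3Ke^{\lambda n/2}$. Thus at time $\ell=K(T+T^4)$,
\[
  P(N_\ell\geq0.8n)\leq3Ke^{-0.15K/T^8}.
\]
If $N_\ell<0.8n$ then $W_\ell(X)$ or $W_\ell(X')$ has fewer than $0.9n$ fixed points. As $K\geq T^{10}$, it follows that
\begin{equation}\label{upper}
  E\left(\frac{\fix W_\ell(X)\cdot\fix W_\ell(X')}{n^2}\right)^K\leq3Ke^{-0.15K/T^8}+0.9^K\leq e^{-0.1K/T^8}.
\end{equation}

On the other hand, let the generators act on $[n]^K\times[n]^K$ through $X$ on the first factor and $X'$ on the second. The left side of \eqref{upper} is $n^{-2K}$ times the trace of $E\,W_\ell$ in this action. Observing the two factors separately gives an observation of cost at most $2T^{-19}$ and conditional entropy at most $2K/T^9$. By \eqref{holevo}, the left side of \eqref{upper} is therefore at least
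\[
  \exp(-2K/T^9-2\ell T^{-19})\geq e^{-3K/T^9}.
\]
This is a contradiction.
\end{proof}

We can now bring in the randomness of the first generator.

\begin{theorem}\label{intermediate}
Let $x_2,\dots,x_t$ be arbitrary, and let $x_1\sim\ESF(\alpha,n)$ with $\alpha\leq n/T^4$. The probability that $X$ is good and $\gamma_{k_0}(X)\leq T^{-200}$ is $o(1)$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{eigen} and \ref{boost}, such an $X$ is $K$-exceptional for some power of two $K$ with $T^{10}\leq K\leq n/T^9$. By \eqref{cycles} we have $C(x_1)\leq n/T^3$ with probability $1-o(1)$. Fix $K$, let $m=\lceil n/K\rceil\geq T^9$, and let $p$ be the probability that $X$ is $K$-exceptional and $C(x_1)\leq n/T^3$. It suffices to show that $p^2\leq e^{-cm}$ for a constant $c>0$.

Recall that $x_1$ can be generated by the Chinese restaurant process (see \cite{crane}). Points are added one at a time. When $i\geq1$ points are present, the next one starts a new cycle with probability $\alpha/(\alpha+i)$, and is inserted directly after any given point with probability $1/(\alpha+i)$. Run the process for $n-m$ steps, obtaining a permutation $y$ of $[n-m]$. Then complete it twice independently, obtaining $x$ and $x'$. Clearly $d(x,x')\leq3m$.

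By Cauchy--Schwarz, with probability at least $p^2$ both completions give $K$-exceptional tuples and $C(y)\leq n/T^3$. In view of Lemma~\ref{drift}, it is enough to show that for each such $y$ the second inequality in \eqref{separated} fails with probability at most $e^{-cm}$.

Expose $x'$ first, and then the $m$ steps that produce $x$. Call one of these steps \emph{clean} if it inserts a point directly after some $a\in[n-m]$ such that
\begin{itemize}
  \item the $y$-cycle of $a$ is longer than $T^2$, and
  \item no earlier step, of either completion, inserted a point directly after any $y^ia$ with $|i|<T^2$.
\end{itemize}
At most $n/T+4mT^2=o(n)$ points $a$ are excluded. So each step is clean with conditional probability at least $1/3$, and at least $m/10$ steps are clean with probability $1-e^{-cm}$.

Given a clean step at $a$, consider the points $b=y^{-i}a$ with $0\leq i<T^2$. Starting from $b$, the permutation $x'$ reaches $y^{T^2}b$ in exactly $T^2$ steps, while $x$ needs more. Hence $x^{T^2}b\neq(x')^{T^2}b$. Different clean steps give disjoint sets of points $b$, so \eqref{separated} holds.
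\end{proof}

\section{Long tuples}

It remains to prove Theorem~\ref{long}. The group $S_K$ acts on $\Omega_K$ by reordering coordinates, and this action commutes with $\Lap$. We will show that wherever the trace of $e^{-\ell\Lap}$ on $\Omega_K$ grows quickly with $K$, much of it comes from large representations of $S_K$, and that it must then decay quickly with $\ell$.

For a partition $\sigma$ of $K$, let $d_\sigma$ be the dimension and $\bar\chi_\sigma=\chi_\sigma/d_\sigma$ the normalized character of the corresponding representation. Let $b(\sigma)$ be the length of the longest row or column of $\sigma$. We use the Jucys--Murphy element
\[
  J=(1\,K)+(2\,K)+\cdots+(K-1\ K).
\]
The restriction of $\sigma$ to $S_{K-1}$ has one summand for each removable box, and $J$ acts on it as the content of the box, that is, its column number minus its row number (see \cite{ov}).

\begin{lemma}\label{dimension}
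There is an absolute constant $0<c_0\leq1$ such that, for all partitions $\sigma$ of $K\geq3$,
\[
  \log d_\sigma\geq c_0K\log(K/b(\sigma)).
\]
\end{lemma}
\begin{proof}
Write $b=b(\sigma)$. The hook length formula gives $d_\sigma\geq K!/(2b)^K\geq(K/2eb)^K$, which suffices if $K/b\geq100$.

In general, let $\tau$ be a $3$-cycle. Then
\[
  (K-1)+(K-1)(K-2)\bar\chi_\sigma(\tau)=\bar\chi_\sigma(J^2)\leq(b-1)^2,
\]
so $\bar\chi_\sigma(\tau)\leq(b-1)^2/(K-1)^2\leq b/K$. Restrict $\sigma$ to $S_3^{\lfloor K/3\rfloor}$ and pick an irreducible summand with probability proportional to its dimension. Each tensor factor of the summand is two-dimensional with probability $\frac23(1-\bar\chi_\sigma(\tau))$. So some summand has $\gg K(1-b/K)$ two-dimensional factors, and this suffices if $K/b\leq100$.
\end{proof}

Let $M_K(\ell)$ be the trace of $e^{-\ell\Lap}$ on $\R^{\Omega_K}$. This is the expected number of $K$-tuples of distinct fixed points of $W_\ell(X)$. It is nonincreasing in $\ell$, and $1\leq M_K\leq nM_{K-1}$.

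\begin{lemma}\label{decay}
Let $n^{0.9}\leq K\leq n$, $j=2\lceil n^{0.1}\rceil$, and $\beta\geq n^{-0.05}$. Suppose that at some time $\ell$ we have $M_{K-i}\leq e^{-\beta i}M_K$ for $1\leq i\leq j+1$. Then at that time
\[
  \ell\,\frac{d}{d\ell}\log M_K\leq\log M_K-c_0\beta K/8.
\]
\end{lemma}
\begin{proof}
Note that $\beta\leq\log n$. Decompose $\R^{\Omega_K}$ into irreducible representations of $S_K$, on each of which $\Lap$ is a scalar. Choose a summand at random, giving one of type $\sigma$ and eigenvalue $\lambda$ the probability $d_\sigma e^{-\ell\lambda}/M_K$. These probabilities are at most $1$, so
\[
  \ell\,\frac{d}{d\ell}\log M_K=-\ell\,E\lambda\leq\log M_K-E\log d_\sigma.
\]
By Lemma~\ref{dimension} it suffices to show that $b(\sigma)\leq Ke^{-\beta/4}$ with probability at least $1/2$.

For $y\in S_K$, computing the trace of $e^{-\ell\Lap}y$ in two ways gives
\[
  M_K\,E\bar\chi_\sigma(y)=E\,\#\{\omega\in\Omega_K:W_\ell(X)\omega=\omega\circ y\}.
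\]
Suppose $y$ is supported within a set of $i\leq j+1$ positions and has $c$ cycles on that set. A tuple counted on the right is determined by one entry in each of those cycles and by $K-i$ distinct fixed points of $W_\ell(X)$. Thus
\begin{equation}\label{character}
  E\bar\chi_\sigma(y)\leq\min(1,n^cM_{K-i}/M_K)\leq n^{c/2}e^{-\beta i/2}.
\end{equation}

Expand $J^j$ as a sum of products $(a_1\,K)\cdots(a_j\,K)$. There are at most $\binom jqj^qK^{j-q}$ terms in which exactly $q$ of the indices repeat an earlier index. Such a term involves $j-q+1$ positions. It has at most $q+1$ cycles on them, since a new index only lengthens a cycle and a repeated index creates at most one more. By \eqref{character},
\[
  E\bar\chi_\sigma(J^j)\leq\sqrt n\,\bigl(Ke^{-\beta/2}+j\sqrt n\bigr)^j.
\]

For a lower bound, note that $b=b(\sigma)\geq\sqrt K$, so there are at most $\sqrt K$ rows of length $b$, and likewise for columns. Hence some removable box has content of absolute value at least $b-\sqrt K$. By Frobenius reciprocity the corresponding summand has dimension at least $d_\sigma/K$. As $j$ is even,
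\[
  \bar\chi_\sigma(J^j)\geq(b(\sigma)-\sqrt K)^j/K.
\]
Markov's inequality now shows that, with probability at least $1/2$,
\begin{align*}
  b(\sigma)/K&\leq K^{-1/2}+(2K\sqrt n)^{1/j}\bigl(e^{-\beta/2}+j\sqrt n/K\bigr)\\
  &\leq(1+O(n^{-0.09}))e^{-\beta/2}+O(n^{-0.3}).
\end{align*}
This is at most $e^{-\beta/4}$ throughout the range $n^{-0.05}\leq\beta\leq\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{long}]
We may assume $\gamma_k>0$. Let $\ell_0=k(\log n)/\gamma_k$, so that $M_K(\ell)\leq2$ whenever $K\leq k$ and $\ell\geq\ell_0$. Let $p=32/c_0$ and
\[
  \Psi(\ell)=\max_{k/2\leq K\leq n}K^{-p}\log M_K(\ell).
\]
This is continuous and nonincreasing, and $\Psi(\ell_0)\leq(k/2)^{1-p}\log n$.

Suppose that $\ell\geq\ell_0$ and $\Psi(\ell)\geq n^{0.96-p}$, and let $K$ attain the maximum. Since $k=n^{1-o(1)}$ we have $\log M_K\geq n^{0.96-o(1)}$, so $K>k$. For $1\leq i\leq2\lceil n^{0.1}\rceil+1$, maximality gives
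\[
  \log M_{K-i}\leq(1-i/K)^p\log M_K\leq\log M_K-\beta i,\qquad\beta=\frac{p\log M_K}{2K}\geq n^{-0.05}.
\]
Lemma~\ref{decay} then gives $\ell\frac d{d\ell}\log M_K\leq-\log M_K$. This holds for every maximizing $K$, so the right derivative of $\ell\Psi(\ell)$ is at most $0$. Consequently
\[
  \Psi(\ell)\leq\max\bigl(n^{0.96-p},\ \ell_0\Psi(\ell_0)/\ell\bigr)\qquad(\ell\geq\ell_0).
\]
Take $\ell=\ell_0(2n/k)^p\log^2n$. Then $\log M_n(\ell)\leq n^p\Psi(\ell)\leq k/\log n$.

Now let $\rho$ be an irreducible representation of $S_n$ with $d_\rho>1$, and let $v\in\rho$ be a unit eigenvector of $\Lap$ with eigenvalue $\lambda$. First suppose $b(\rho)\leq n-k/2$. Then $\log d_\rho\geq c_0k/2$ by Lemma~\ref{dimension}. Since $\R^{\Omega_n}$ is the regular representation, we have $d_\rho e^{-\ell\lambda}\leq M_n(\ell)$. Hence
\[
  \lambda\gg k/\ell=\gamma_k\,(2n/k)^{-p}\log^{-3}n.
\]

Otherwise $b(\rho)=n-i$ with $i<k/2$, and either $\rho$ or $\rho\otimes\op{sgn}$ occurs in $\R^{\Omega_i}$. So $\rho\otimes\rho$ occurs in the permutation representation on $\Omega_i\times\Omega_i$, each orbit of which is a copy of $\Omega_{i'}$ for some $i'\leq k$. The vector $v\otimes v$ has energy at most $2\lambda$, and its projection to the $S_n$-invariant vectors has squared norm $1/d_\rho\leq1/2$. Hence $\lambda\geq\gamma_k/4$.
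\end{proof}

Theorem~\ref{reduction} follows from Theorem~\ref{intermediate} with $T=\lceil(\log n)^{A+4}\rceil$ and Theorem~\ref{long} with $k=k_0$.

Finally we deduce Theorem~\ref{main}. By \cite[Section~3]{eberhard}, the group $\langle\pi_1,\dots,\pi_t\rangle$ is transitive with probability $e^{-n(\alpha/n)^t}+O(1/\log n)$, uniformly in $\alpha$. If it is intransitive then $\gamma=0$. This settles the case $n(\alpha/n)^t>\log n$, in which both sides are $o(1)$. In the remaining case $\alpha\leq n^{1-1/t}\log n$, and by Theorem~\ref{short} transitivity implies $\gamma_r\geq\log^{-7}n$ outside an event of probability $o(1)$. Conditioning on $\pi_2,\dots,\pi_t$ and applying Theorem~\ref{reduction} with $A=7$ completes the proof. Corollary~\ref{cor} is the case $t=2$, $\alpha=1$.

\end{document}
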